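\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\T}{\mathcal T}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\textbf{Almost global existence for gravity water waves in the KdV regime}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the lifespan of two-dimensional gravity water waves in a shallow tank. For depth $h$ and amplitude of order $h^3$, the classical theory reaches the KdV time $h^{-2}$. We prove that for almost every analytic initial profile, of any size, the solution exists up to time $h^{-K}$ for every $K$ and stays close to an invariant torus of the KdV equation. The main tool is an almost conservation law of arbitrarily high order in Gevrey spaces.
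\end{abstract}

\section{Introduction}

We consider the Cauchy problem for the gravity water wave equations
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad \psi_t=-h^{-1}\eta-\tfrac12\psi_x^2+\tfrac12(1+\eta_x^2)B^2 .
\end{equation}
The fluid occupies $-h<y<\eta(t,x)$, $\psi$ is the trace of the velocity potential, and $G(\eta)$ is the Dirichlet--Neumann operator. The velocity at the surface is $(V,B)$, where
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
\]
Gravity is normalized to $1/h$, so that long waves have unit speed. We take $\eta,\psi$ even and $1$-periodic, which describes a tank with vertical walls. The function $\eta$ has mean zero, and $\psi$ is defined modulo constants. Smooth solutions exist locally in time and are unique \cite{La,ABZ}.

Periodic waves do not decay, and their lifespan is poorly understood. For data of size $\varepsilon$ in deep water, Berti, Feola and Pusateri \cite{BFP} and Wu \cite{Wu} reached the time $\varepsilon^{-3}$. In finite depth, cubic energy estimates were obtained in \cite{HIT}. Almost global existence, meaning a lifespan $\varepsilon^{-K}$ for every $K$, was proved by Berti and Delort \cite{BD} for even solutions, and in \cite{BMM} without parity. Both results require surface tension. For pure gravity waves, global solutions are known in special families, such as the quasi-periodic standing waves of \cite{BBHM}.

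We turn to the KdV regime, in which $h\to0$ and
\begin{equation}\label{u}
\eta=-\tfrac23h^3(u+\check u),\qquad \psi_x=-\tfrac23h^2(u-\check u),\qquad \check u(x)=u(-x).
\end{equation}
Here $u$ has mean zero and is of order one. Every even pair can be written in this way. In a moving frame, on the time scale $h^{-2}$, the profile $u$ follows the KdV equation
\begin{equation}\label{kdv}
u_t=\mathrm{KdV}(u):=-u_{xxx}+6uu_x .
\end{equation}
Existence on this time scale goes back to Craig \cite{Cr}, Schneider and Wayne \cite{SW}, and Alvarez-Samaniego and Lannes \cite{AL}. Bambusi \cite{Ba} computed the next order of the normal form for periodic waves. Since KdV solutions are global and almost periodic, one may ask whether the water wave survives much longer. We know of no result that gives even the time $h^{-2-\epsilon}$ for general data in this regime.

We show that typical waves outlive every power of $1/h$. Below, $G^\sigma$ is the Gevrey space of functions analytic in a strip of half-width $\sigma$, with norm $\|\cdot\|_\sigma$. The set $\T(u_0)$ is the invariant torus of \eqref{kdv} through $u_0$. Both are defined in Section 2.

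\begin{theorem}\label{thm}
Let $\sigma_0,\varepsilon>0$, let $\varphi\in G^{\sigma_0}$ be real, and put
\begin{equation}\label{random}
u_0=\varphi+\varepsilon\sum_{n\ge1}e^{-2\pi\sigma_0n}(a_n\cos2\pi nx+b_n\sin2\pi nx),
\end{equation}
where the $a_n,b_n$ are independent and uniform on $[-1,1]$. Almost surely there are $\sigma_*,C>0$ with the following property. For every $K\ge1$ there is $h_0>0$ such that, if $h<h_0$ and $\|u(0)-u_0\|_{\sigma_0/2}\le h$, the solution of \eqref{ww}--\eqref{u} exists and is smooth for
\[
|t|\le h^{-K}.
\]
Moreover, there is a function $u^a$, quasi-periodic in $t$, such that for these times
\[
\|u(t)-u^a(t)\|_{H^K}\le h^K,\qquad \dist_{G^{\sigma_*}}(u^a(t),\T(u_0))\le Ch .
\]
\end{theorem}

No smallness is imposed on $\varphi$ or $\varepsilon$. Since $\varepsilon$ may also be arbitrarily small, the admissible profiles are dense.

One step of the proof resembles an idea of Huang and Wang \cite{HW}. They measure analyticity with a hyperbolic cosine multiplier and correct the resulting Gevrey energy by the $I$-method \cite{CKSTT}. Each correction raises the order of the almost conservation law and lengthens the time for which a given radius survives. We also correct a Gevrey energy, to arbitrary order, in the last of the following steps.
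\begin{description}
\item[(1)] The KdV frequencies of $u_0$ are almost surely nonresonant (Section 3).
\item[(2)] This gives an approximate solution of arbitrary accuracy. It also gives an approximate flow for the surface particles and approximate solutions of the linearized equation at low frequency (Section 4).
\item[(3)] In the coordinates of these particles, the Gevrey energy of the error can be corrected to any order. Its increment is then controlled by the low frequencies, which are handled by duality with (2) (Section 5).
\end{description}
In (3) we divide only by \emph{sums} of linear frequencies. Their differences, which are too small in the absence of surface tension, never occur.

Theorem \ref{thm} does not cover every profile, nor small waves at a fixed depth. We leave these questions open.

Finally, we record the origin of the other ideas used. The linearization formula is due to Lannes \cite{La}, and the straightening of the surface flow follows \cite{BBHM}. Lemma \ref{adiab} is a form of superadiabatic iteration \cite{Ne}. Absorbing a derivative by shrinking the radius is the Cauchy--Kovalevskaya device, used for water waves in \cite{KN}. Nonresonance through amplitude-dependent frequencies comes from Bourgain \cite{Bo} and from Bernier and Gr\'ebert \cite{BG}, who also use sixth order terms. For stability on shorter time scales near KdV tori, see \cite{KM2,GH} for perturbed KdV equations and \cite{BP,BM} for the Fermi--Pasta--Ulam chain.

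\section{Preliminaries}

Constants $C,c>0$ are independent of $h$, which is always small.

\subsection{Gevrey spaces and the Dirichlet--Neumann operator}

Let $\tau_af=f(\cdot+a)$, and let $|D|$ have symbol $|n|$. Let $\Pi_M$ be the projection on the frequencies $1\le|n|\le M$, with range $E_M$. The space $G^\sigma$ consists of the complex functions of mean zero for which
\[
\|f\|_\sigma^2=\sum_{n\ne0}\cosh(4\pi\sigma n)\,n^2|\hat f_n|^2=\tfrac12\|\tau_{i\sigma}f\|_0^2+\tfrac12\|\tau_{-i\sigma}f\|_0^2
\]
is finite. Thus $\|\cdot\|_0$ is an $H^1$ norm. Suppose that a holomorphic map $F$ between Sobolev spaces commutes with real translations, and that $\tau_af$ stays in its domain for $|\im a|\le\sigma$. Then
\begin{equation}\label{shift}
\tau_aF(f)=F(\tau_af),\qquad |\im a|\le\sigma ,
\end{equation}
because the Fourier coefficients of both sides are holomorphic in $a$ and agree for real $a$. This turns Sobolev bounds into Gevrey bounds with no loss of radius.

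For $X(\alpha)=\alpha+\beta(\alpha)$ and $\tilde\eta=\eta\circ X$, define
\[
\mathcal G[\beta,\tilde\eta](\psi\circ X)=X_\alpha\,(G(\eta)\psi)\circ X .
\]
This operator is symmetric, and it commutes with joint translations of all its arguments. Put $G_0=G(0)=2\pi|D|\tanh(2\pi h|D|)$.

\begin{lemma}\label{DN}
$\mathcal G$ extends holomorphically to the following sets of complex data.

(a) If $\varrho=\|\beta'\|_\infty+\|\tilde\eta'\|_\infty+h^{-1}\|\tilde\eta\|_\infty\le c$, then $\mathcal G=G_0^{1/2}(1+A)G_0^{1/2}$ with $\|A\|_{L^2\to L^2}\le C\varrho$.

(b) If $1\le s\le3$ and $\|\eta\|_{H^{s+1}}\le ch$, then $\|G(\eta)\psi\|_{H^{s-1}}\le Ch\|\psi_x\|_{H^s}$.

(c) If $\|\beta\|_{C^3}+h^{-1}\|\tilde\eta_0\|_{C^3}\le c$ and $\|\tilde\eta-\tilde\eta_0\|_{H^{5/2}}\le h^C$, then $\|\mathcal Gq\|_{H^{3/2}}\le h^{-C}\|q\|_{H^{5/2}}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ map $S=\mathbb T\times(-h,0)$ onto the fluid domain, bottom to bottom, with $\Sigma(\alpha,0)=(X,\tilde\eta)$. Put $\mathsf H=\det(D\Sigma)D\Sigma^{-1}D\Sigma^{-T}$. Let $q^*$ be harmonic in $S$, with trace $q$ on the top and zero normal derivative on the bottom. Let $\mathsf P$ be the orthogonal projection onto gradients of functions vanishing on the top. The pulled back potential $\mathsf f$ satisfies $\mathsf P\mathsf H\nabla\mathsf f=0$. Hence
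\[
\nabla\mathsf f=(1+\mathsf P(\mathsf H-1))^{-1}\nabla q^*,\qquad
\int_{\mathbb T}(\mathcal Gq)\,r|_{y=0}=\int_S\mathsf H\nabla\mathsf f\cdot\nabla r\quad(r\in H^1(S)).
\]
The Neumann series converges holomorphically in any space on which $\mathsf P$ is bounded and $\mathsf H-1$ is a small multiplier.

For (a), take $\Sigma=(X,\,y+(1+y/h)\tilde\eta)$, work in $L^2$, and use $\|\nabla q^*\|_{L^2}=\|G_0^{1/2}q\|_{L^2}$.

For (b), take the same $\Sigma$ with $\beta=0$ and work in $L^2_yH^s_x$, where $\mathsf P$ has norm one. Take $r$ independent of $y$, and use $G_0\le h(2\pi|D|)^2$.

For (c), use the previous $\Sigma$ for $\tilde\eta_0$. Add to its second component an $H^3(S)$ extension of $\tilde\eta-\tilde\eta_0$ that vanishes on the bottom. Work in $H^2(S)$ with the norm $\sum_{|j|\le2}h^{|j|}\|\partial^j\cdot\|_{L^2}$. After dilation by $1/h$, elliptic regularity in a strip of unit depth shows that $\mathsf P$ is bounded uniformly in $h$. Since $H^2(S)$ is an algebra, $\mathsf H-1$ is a small multiplier. Finally, $\mathcal Gq$ is the trace of $(\mathsf H\nabla\mathsf f)_2\in H^2(S)$.
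\end{proof}

We shall use the shape derivative formula \cite{La}
\begin{equation}\label{shape}
d_\eta G(\eta)\psi\cdot\dot\eta=-G(\eta)(B\dot\eta)-\partial_x(V\dot\eta).
\end{equation}

\begin{lemma}\label{long}
In the variable \eqref{u}, the system \eqref{ww} reads $u_t=\mathcal X(u)$, where
\[
\mathcal X(u)=-u_x+\tfrac{h^2}6\big(\mathrm{KdV}(u)+\mathcal C(u)\big)+h^4\mathcal P_h(u),\qquad
\mathcal C(u)=\partial_x^3\check u-\partial_x(2u\check u+\check u^2).
\]
Also $V=-\frac23h^2(u-\check u)+h^4\mathcal V_h(u)$. Uniformly in $\sigma\in[0,1]$, the maps $\mathcal P_h,\mathcal V_h$ are holomorphic on $\|\partial_x^5u\|_\sigma\le h^{-1}$ and are bounded in $G^\sigma$ by $C(1+\|\partial_x^5u\|_\sigma)^3$.
\end{lemma}

\begin{proof}
Lemma \ref{DN}(b), Taylor's formula in $\eta/h$ and \eqref{shape} give
\[
h^{-1}G(\eta)\psi=-\psi_{xx}-\tfrac{h^2}3\psi_{xxxx}-h^{-1}(\eta\psi_x)_x+O(h^6),\qquad B=O(h^3).
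\]
The remainders are at most cubic in $1+\|u\|_{H^6}$. Substitution proves the case $\sigma=0$. As functions of $(\eta,\psi)$ the remainders commute with translations, so \eqref{shift} gives the general case.
\end{proof}

The symmetry $(t,\psi)\mapsto(-t,-\psi)$ of \eqref{ww} means that $\mathcal X$ is reversed by $u\mapsto\check u$, and that $V(\check u)=-V(u)$.

\subsection{Birkhoff coordinates for KdV}

We quote the following from \cite{KP} and \cite[Theorems 1.1 and 1.2]{KMo}. The reflection symmetry is proved in \cite{KM1}.

\begin{proposition}\label{birk}
There is a real analytic diffeomorphism $\Phi$ of the real subspace of $G^0$, with $\Phi(0)=0$ and $d\Phi(0)=\mathrm{id}$, which commutes with translations and with $u\mapsto\check u$. With $\zeta=\Phi(u)$ and $I_n=\hat\zeta_n\hat\zeta_{-n}/(2\pi n)$, equation \eqref{kdv} becomes
\[
\partial_t\hat\zeta_{\pm n}=\pm i\omega_n(I)\hat\zeta_{\pm n},\qquad n\ge1.
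\]
The map $I\mapsto(\omega_n-(2\pi n)^3)_{n\ge1}\in\ell^\infty$ is real analytic for the norm $|I|=\sum n^3|I_n|$, and
\begin{equation}\label{twist}
\omega_n=(2\pi n)^3-6I_n+O(|I|^2).
\end{equation}
\end{proposition}

We write $\omega_n(u)$ for $\omega_n(I)$. The torus $\T(u_0)$ is the set of real functions with the same actions $I_n$ as $u_0$.

\begin{lemma}\label{gev}
Let $u_0$ be real and analytic, $\T=\T(u_0)$ and $\T'=\Phi(\T)$. There are $\sigma_*,\rho_*>0$ such that $\T$ and $\T'$ are bounded in $G^{2\sigma_*}$. Moreover, uniformly in $\sigma\in[0,\sigma_*]$, the maps $\Phi$ and $\Phi^{-1}$ are bounded holomorphic maps into $G^\sigma$ on the complex $\rho_*$-neighbourhoods in $G^\sigma$ of $\T$ and $\T'$, respectively.
\end{lemma}

\begin{proof}
Both tori are compact in $G^0$ and invariant under real translations. So the two maps extend to bounded holomorphic maps on complex $G^0$-neighbourhoods. Since $\|\tau_{ib}u_0-u_0\|_0\to0$ as $b\to0$, \eqref{shift} shows that $\Phi(u_0)$ is analytic. Thus $\T'$ is bounded in some $G^\sigma$ with $\sigma>0$, and $\|\tau_{ib}\zeta-\zeta\|_0\to0$ uniformly on $\T'$. By \eqref{shift} the same holds for $\T$. If $\sigma_*,\rho_*$ are small, the translates with $|\im a|\le\sigma$ of points of the stated neighbourhoods therefore stay in the $G^0$-neighbourhoods. Apply \eqref{shift} once more.
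\end{proof}

\section{Lower bounds for the small divisors}

For a finitely supported integer sequence $k=(k_n)_{n\ge1}$, put $[k]=\sum n|k_n|$.

\begin{definition}
Let $\mathcal K_L$ be the set of nonzero $k=k'+k''$ with $[k']\le L$, $\sum|k_n''|\le2$ and $\operatorname{supp}k''\subset[1,L^2]$. We call $u_0$ nonresonant if, for all large integers $L$,
\[
|k\cdot\omega(u_0)|\ge\exp(-L^{4/5}),\qquad k\in\mathcal K_L .
\]
\end{definition}

For $0<s\le1$ we have
\begin{equation}\label{count}
\sum_ke^{-s[k]}=\prod_{n\ge1}\frac{1+e^{-sn}}{1-e^{-sn}}\le e^{C/s}.
\end{equation}
Taking $s=L^{-1/2}$ gives $\#\mathcal K_L\le e^{C\sqrt L}$.

\subsection{Two Taylor coefficients}

\begin{lemma}\label{taylor}
Let $\kappa=2\pi j$ and $\lambda=2\pi n$. The coefficient of $a^2$ in $\omega_n(a\cos\kappa x)$ is $-\frac3{2\kappa}\delta_{nj}$. If $n>2j$, then
\[
\omega_n(a\cos\kappa x)=\lambda^3-\frac{3\lambda}{2\kappa^2(\lambda^2-\kappa^2)^2}\,a^4+O(a^5).
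\]
\end{lemma}

\begin{proof}
We have $I_j=a^2/(4\kappa)+O(a^3)$, and the other actions are $O(a^4)$. So the first claim follows from \eqref{twist}.

Let $n>2j$. By translation invariance, the quadratic Taylor term of $\Phi^{\pm1}(a\cos\kappa x)$ contains only the frequencies $\pm2j$. Hence $I_n=O(a^6)$. By \eqref{twist} we may replace $a\cos\kappa x$ by $U=\Phi^{-1}(a\cos\kappa x)$, at the cost of $O(a^5)$.

The KdV flow rotates the only nonzero coordinate of $U$. So $U$ is a travelling wave, with speed $c=-\kappa^2+O(a^2)$. With $\mathsf m_p=\int_0^1U^p$,
\[
U''=3U^2+cU-3\mathsf m_2,\qquad U'^2=2U^3+cU^2-6\mathsf m_2U-5\mathsf m_3-2c\mathsf m_2 .
\]
The last constant comes from $\int U'^2=-\int UU''$. The first equation gives $U=a\cos\kappa x-\frac{a^2}{2\kappa^2}\cos2\kappa x+O(a^3)$. Therefore, modulo $O(a^5)$,
\begin{equation}\label{moments}
c\,\mathsf m_3=\mathsf m_4=\tfrac32\mathsf m_2^2=\tfrac38a^4 .
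\end{equation}

For $s$ near $\lambda^2-\kappa^2$, put $\gamma=s+2U$ and $E=(s-c)/4$. By the equations for $U$, the quantity
\[
\mu^2:=4\big[(E-U)\gamma^2+\gamma U''-U'^2\big]=s^3-cs^2-12\mathsf m_2s+20\mathsf m_3+8c\mathsf m_2
\]
does not depend on $x$. Take $\mu>0$. The definition of $\mu$ says that $\chi=\gamma^{1/2}\exp(\frac{i\mu}2\int_0^x\gamma^{-1})$ solves $\chi''=(U-E)\chi$. Hence $f=\chi^2$ satisfies $f'''=4(U-E)f'+2U'f$, and
\[
-f'''+(6U+c)f'=\gamma f'-\gamma'f=i\mu f .
\]
By the implicit function theorem, choose $s$ so that $\mu\int_0^1\gamma^{-1}=\lambda$. Then $f'$ is a periodic eigenfunction, with eigenvalue $i\mu$, of KdV linearized at $U$ in the moving frame. In Birkhoff coordinates the nonzero eigenvalues are $\pm i(\omega_l+2\pi lc)$. Letting $a\to0$ and using $n>2j$, we identify $\mu=\omega_n+c\lambda$.

Write $\int_0^1\gamma^{-1}=S/s$, where $S=1+4\mathsf m_2s^{-2}-8\mathsf m_3s^{-3}+16\mathsf m_4s^{-4}+O(a^5)$. Using \eqref{moments}, we find modulo $O(a^5)$
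\begin{align*}
\lambda^2+c&=(\mu S/s)^2+c=s-4\mathsf m_2s^{-1}+4\mathsf m_3s^{-2}-8\mathsf m_2^2s^{-3},\\
\mu/\lambda&=s/S=s-4\mathsf m_2s^{-1}+8\mathsf m_3s^{-2}-8\mathsf m_2^2s^{-3}.
\end{align*}
Subtracting gives $\omega_n=\lambda^3+4\lambda\mathsf m_3s^{-2}+O(a^5)$, which is the claim.
\end{proof}

\subsection{The measure estimate}

We use Cartan's estimate \cite[Lecture 11]{Le}, applied along a chain of discs, in the following form. Suppose $f$ is holomorphic with $|f|\le1$ on a fixed complex neighbourhood of $[0,1]$, and $|f(0)|\ge e^{-d}$ with $d\ge1$. Then for $\ell>0$
\begin{equation}\label{cartan}
|\{t\in[0,1]:|f(t)|\le e^{-\ell}\}|\le Ce^{-c\ell/d}.
\end{equation}

\begin{proposition}\label{generic}
The profile \eqref{random} is almost surely nonresonant.
\end{proposition}

\begin{proof}
For $A$ large, the compact convex set $\mathcal S=\{u\text{ real}:|\hat u_n|\le Ae^{-2\pi\sigma_0|n|}\}$ contains all $u_0-t\varphi$, $0\le t\le1$, and their Fourier truncations. Let $k\in\mathcal K_L$, with $L$ large. By Proposition \ref{birk}, $F=k\cdot\omega$ is holomorphic and bounded by $L^7$ on the complex $3\rho$-neighbourhood of $\mathcal S$ in $G^0$. Here $\rho$ is independent of $L$ and $k$.

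\textbf{Step 1. A point where $F$ is not small.} Suppose first that $k_j\ne0$ for some $j\le L^{3/4}$. By Lemma \ref{taylor}, the coefficient of $a^2$ in $F(a\cos2\pi jx)$ has modulus at least $\varkappa=c/L$.

Otherwise $k$ has $r\le L^{1/4}+2$ nonzero entries, all with $L^{3/4}<n\le L^2$. The nonzero rational function $z\mapsto\sum k_nn(n^2-z)^{-2}$ has at most $2r-2$ zeros. So at $z=j^2$, for some $j\le2r$, its value is a nonzero rational number with denominator at most $L^{8r}$. By Lemma \ref{taylor}, the coefficient of $a^4$ in $F(a\cos2\pi jx)$ has modulus at least $\varkappa=L^{-Cr}$.

In both cases, take a finite difference in $a$, of order two or four, with step $\varkappa L^{-C}$. Cauchy's estimates on $|a|\le\rho/L$ then give a real $u_*=a\cos2\pi jx$ with $\|u_*\|_0\le\rho$ and $|F(u_*)|\ge\varkappa^5L^{-C}$. Thus $|F(u_*)|\ge L^7e^{-d}$, where
\begin{equation}\label{cases}
j\le L^{3/4},\ d=C\log L,\qquad\text{or}\qquad j\le CL^{1/4},\ d=CL^{1/4}\log L .
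\end{equation}

\textbf{Step 2. Polar coordinates.} We argue as in \cite{BrG}. Replacing $u_0$ by $\Pi_{L^2}u_0$ changes $F$ by less than $e^{-L}$. The truncation is uniformly distributed in a box $\mathcal B\subset\mathbb R^{2L^2}$ with centre $\Pi_{L^2}\varphi$. The convex set
\[
\mathcal B'=\mathcal B+[0,1]\,(u_*-\Pi_{L^2}\varphi)
\]
contains $\mathcal B$ and $u_*$, and lies within distance $\rho$ of $\mathcal S$. Adding a segment $[0,1]v$ to a box with sides $l_i$ multiplies its volume by $1+\sum|v_i|/l_i$. Hence $|\mathcal B'|\le C(L^2+e^{2\pi\sigma_0j})|\mathcal B|$.

A uniform point of $\mathcal B'$ can be written as $u_*+t(v-u_*)$, where $v\in\partial\mathcal B'$ and $t\in[0,1]$ are independent and $t$ has density at most $2L^2$. Apply \eqref{cartan} on each ray and use \eqref{cases}:
\[
\mathbb P\big(|F(u_0)|\le e^{-L^{4/5}}\big)\le CL^2(L^2+e^{2\pi\sigma_0j})\,e^{-cL^{4/5}/d}\le\exp(-L^{0.54}).
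\]
Since $\#\mathcal K_L\le e^{C\sqrt L}$, the Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Approximate solutions}

From now on $u_0$ is fixed and nonresonant, and $\sigma_*\le\sigma_0/2$ is given by Lemma \ref{gev}. Put
\[
m=\lfloor h^{-1/200}\rfloor,\qquad M=m^2,\qquad \sigma_1=1/m .
\]

\begin{proposition}\label{approx}
There are $C,c_0>0$ with the following property. Let $N\ge1$, let $h$ be small depending on $N$, and let $\|u(0)-u_0\|_{\sigma_*}\le h$. Then there are real functions $u^a(t,x)$ and $\beta(t,\alpha)$, quasi-periodic in $t$, with $\beta$ odd and $1$-periodic in $\alpha$, such that:

(i) Both are holomorphic when the imaginary parts of their arguments are at most $c_0$, and there $|u^a|\le C$ and $|\beta|\le h^{3/2}$. For real $t$, $\dist_{G^{\sigma_*}}(u^a(t),\T)\le Ch$.

(ii) Put $X=\alpha+\beta$. For real $t$ and $|\im\alpha|\le c_0$,
\[
\|u^a(0)-u(0)\|_{\sigma_1/4}+\|\partial_tu^a-\mathcal X(u^a)\|_{\sigma_1/4}+|X_t-V(u^a)\circ X|\le h^N .
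\]

(iii) For real $t_0$ and real $f$ with $\|f\|_{\sigma_1}\le1$, there is a real $e(t)$ such that $\|e(t_0)-f\|_{\sigma_1/4}\le h^N$ and
\[
\|e(t)\|_{\sigma_1}+h^{-N}\|\partial_te-d\mathcal X(u^a)e\|_{\sigma_1/4}\le C(1+|t-t_0|).
\]
\end{proposition}

\subsection{An averaging step}

Let $D(\rho)$ be the $\rho$-neighbourhood of a set $D_0$ in a finite-dimensional complex normed space. Let $Y_0$ be a holomorphic vector field on $D(\rho)$. Suppose that for $|t|\le T_0$ its flow $\phi^t$ is defined on $D(\rho/\Gamma)$, preserves $D_0$, and satisfies $\|(d\phi^t)^{\pm1}\|\le\Gamma$, where $\Gamma\ge1$. For an even probability density $g$ on $[-T_0,T_0]$, set
\[
\mathcal AR=\int(\phi^t)^*R\,g(t)\,dt .
\]

\begin{lemma}\label{avg}
Let $Z,R$ be holomorphic fields on $D(\rho)$ with $\|Z\|\le\mu$ and $\|R\|\le\nu\le\mu$. Assume $\Gamma^2T_0\nu\le c\rho$. Then on $D(\rho/4\Gamma)$ there is a change of variables $\Psi$ with $\|\Psi^{\pm1}-\mathrm{id}\|\le\Gamma T_0\nu$ and
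\[
\Psi^*(Y_0+Z+R)=Y_0+Z+\mathcal AR+R',\qquad \|\mathcal AR\|\le\Gamma\nu,\quad \|R'\|\le C\Gamma^3T_0\mu\nu/\rho .
\]
If a linear involution reverses $Y_0$ and $R$, then it reverses $\mathcal AR$ and commutes with $\Psi$.
\end{lemma}

\begin{proof}
Let $g_1(t)=\int_{-\infty}^tg-\mathbf 1_{t>0}$, which is odd, and let $\chi=\int(\phi^t)^*R\,g_1(t)\,dt$. Then $\|\chi\|\le\Gamma T_0\nu$ on $D(\rho/\Gamma)$. Integration by parts gives $[Y_0,\chi]=R-\mathcal AR$. Let $\Psi^s$ be the flow of $\chi$, and take $\Psi=\Psi^1$. Taylor's formula gives
\[
R'=\int_0^1(\Psi^s)^*[\chi,\,Z+sR+(1-s)\mathcal AR]\,ds .
\]
Cauchy's estimate bounds $R'$. The last assertion follows from the parities of $g$ and $g_1$.
\end{proof}

\subsection{The proof of Proposition \ref{approx}}

Write $e^{i\theta}\zeta$ for the rotation $\hat\zeta_{\pm n}\mapsto e^{\pm i\theta_n}\hat\zeta_{\pm n}$. Quantities written $h^{o(1)}$ may depend on $N$.

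\textbf{Step 1. Truncation.} Put $\mathcal W=\frac{h^2}6\mathcal C+h^4\mathcal P_h$ and $\tilde\omega_n=-2\pi n+\frac{h^2}6\omega_n(I)$. Let $Y_0$ generate the flow $\phi^t\zeta=e^{it\tilde\omega}\zeta$. For $\zeta\in E_M$, $u=\Phi^{-1}(\zeta)$ and $\alpha\in\mathbb C$, define
\[
Y(\zeta,\alpha)=\big(Y_0(\zeta)+\Pi_Md\Phi(u)\Pi_M\mathcal W(\Pi_Mu),\ V(\Pi_Mu)(\alpha)\big).
\]
The second component describes a particle on the surface. A superscript $1$ denotes the first component. The truncation error is
\begin{align*}
\mathcal E(\zeta)&=\mathcal X(u)-d\Phi^{-1}(\zeta)Y^1(\zeta)\\
&=\mathcal W(u)-\Pi_M\mathcal W(\Pi_Mu)+d\Phi^{-1}(\zeta)(1-\Pi_M)d\Phi(u)\Pi_M\mathcal W(\Pi_Mu).
\end{align*}
The operator $1-\Pi_M$ gains $e^{-cm}$ when the radius decreases by $\sigma_1/4$. So Lemmas \ref{long} and \ref{gev} give
\begin{equation}\label{trunc}
\|\mathcal E(\zeta)\|_{\sigma_1/4}\le e^{-cm}
\end{equation}
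for $\zeta\in E_M$ within a fixed complex neighbourhood of $\T'$ in $G^{\sigma_1}$.

\textbf{Step 2. Averaging.} Choose $c_1\le\pi\sigma_*$ so small that
\[
\T_c=\{e^{i\theta}\Pi_M\Phi(u_0):|\im\theta_n|\le c_1n\}
\]
lies well inside the neighbourhood of $\T'$ given by Lemma \ref{gev} for $\sigma=\sigma_*$. We use Lemma \ref{avg} with
\[
D_0=\T_c\times\{|\im\alpha|\le\sigma_*/4\}
\]
and the norms $\|\zeta\|_\sigma+|\alpha|$, $\sigma\in\{\sigma_*,\sigma_*/2\}$. We also use it for the first component alone, with $\sigma=\sigma_1$. The transformations do not depend on the choice of norm.

The field $Y$ is real and is reversed by $(\zeta,\alpha)\mapsto(\check\zeta,\alpha)$. Its first component is independent of $\alpha$, and its second is odd and periodic in $\alpha$. All these properties persist under Lemma \ref{avg}.

First average along the translation flow of $-\partial_x$, with $g$ uniform on one period and $\Gamma=1$. The rest of $Y$ has size $Ch^2M^3$. Directly from the formulas, $\tau_{-a}\mathcal C(\tau_au)$ and $\tau_au-\tau_{-a}\check u$ have mean zero in $a$. Since $\Phi$ commutes with translations, the new field is $Y_0+R_0$, with
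\[
\|R_0\|\le Ch^4M^{15}\le h^{15/4}.
\]

Next average along $\phi^t$. Put $L=\lceil C_1N\log(1/h)\rceil$, with $C_1$ large, and
\[
\gamma=\tfrac1{12}h^2\exp(-L^{4/5})=h^{2+o(1)} .
\]
Let $g$ be the $L$-fold convolution of the uniform density on $[-e/\gamma,e/\gamma]$. Then $T_0=eL/\gamma$. The characteristic function $\hat g$ is the $L$-th power of a sinc function, so for $j\le2$ and real $s$
\begin{equation}\label{kernel}
|\hat g^{(j)}(s)|\le CT_0^2,\qquad |\hat g^{(j)}(s)|\le CT_0^2e^{-L}\quad\text{if }|s|\ge\gamma .
\end{equation}
On $D(\rho)$, Proposition \ref{birk} gives $|\im\tilde\omega_n|\le Ch^2\rho$ and $\|d\tilde\omega_n\|\le Ch^2$, uniformly in $n$. We may therefore take $\Gamma=C(1+h^2T_0)=h^{-o(1)}$. Each application of Lemma \ref{avg} multiplies the remainder by at most $h^{7/4-o(1)}$ and the radius by $h^{o(1)}$.

After a number of steps depending only on $N$, we obtain a map
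\[
\Psi(\xi,\alpha)=(\Psi^1(\xi),\ \alpha+\mathsf b(\xi,\alpha))
\]
such that, on $D(\rho)$ with $\rho=h^{o(1)}$ and in all three norms,
\begin{equation}\label{nf}
\Psi^*Y=Y_0+\mathcal AF+R,\qquad \|F\|\le h^3,\quad \|R\|\le h^{N+2},\quad \|\Psi^{\pm1}-\mathrm{id}\|\le h^{3/2}.
\end{equation}
Here $F$ is the sum of the successive remainders, starting with $R_0$.

\textbf{Step 3. The harmonics of $\mathcal AF$.} Let $\xi^0=(\Psi^1)^{-1}\Pi_M\Phi(u(0))$. Change $\xi^0$ by at most $e^{-M}$ in $G^{\sigma_*}$ so that all its coefficients are nonzero. It lies within $Ch$ of $\Pi_M\T'$ in $G^{\sigma_*}$. Hence
\begin{equation}\label{strip}
\dist_{G^{\sigma_*/2}}(e^{i\theta}\xi^0,\T_c)\le Ch\qquad\text{if }|\im\theta_n|\le c_1n .
\end{equation}
For $k\in\mathbb Z^M$, let $F_k$ be the mean over real $\theta$ of $e^{-ik\cdot\theta}(e^{i\theta})^*F$. We claim that on the real torus through $\xi^0$, for $|\im\alpha|\le\sigma_*/4$, and in the norms with $\sigma=\sigma_*/2$ and $\sigma=\sigma_1$,
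\begin{equation}\label{harm}
\|\mathcal AF-F_0\|+\|d(\mathcal AF-F_0)\|\le h^{N+1}.
\end{equation}

Use the Fourier basis, normalized in the norm under consideration. Each entry of $F_k(\xi)$ or $dF_k(\xi)$ is a Fourier coefficient in $\theta$ of the same entry of $F(e^{i\theta}\xi)$ or $dF(e^{i\theta}\xi)$. Its index is $k'=k-k''$, where $\sum|k_n''|\le2$ and $k''$ depends only on the entry. By \eqref{strip}, the entry is bounded by $Ce^{-c_1[k']}$.

Write $d\phi^t=e^{it\tilde\omega}(1+t\mathsf N)$, where $\mathsf N^2=0$. Then
\[
\mathcal AF_k=\int e^{itk\cdot\tilde\omega}(1-t\mathsf N)F_k\,g(t)\,dt .
\]
In particular $\mathcal AF_0=F_0$, since $g$ is even. In general, $\mathcal AF_k$ and its differential are bounded by
\[
h^{-C}\max_{j\le2}|\hat g^{(j)}(k\cdot\tilde\omega)|\sum_{k''}(1+[k-k''])\,e^{-c_1[k-k'']}.
\]
By \eqref{count}, the terms with $[k']>L$ contribute at most $h^{-C}e^{-c_1L/2}$. By \eqref{kernel}, it remains to show that $|k\cdot\tilde\omega|\ge\gamma$ when $k\ne0$ and $[k']\le L$. There are three cases.
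\begin{itemize}
\item If $\sum nk_n\ne0$, then $|k\cdot\tilde\omega|\ge2\pi-Ch^2M^3\ge1$.
\item Suppose $\sum nk_n=0$ and $k''$ has an index $n>L^2$. Then $k''$ has entries of opposite signs at $n$ and at some $n'$ with $0<|n-n'|\le L$. Hence $|k\cdot\omega|\ge(2\pi)^3(n^2-L^3)-CL\ge1$.
\item Otherwise $\sum nk_n=0$ and $k\in\mathcal K_L$. The frequencies differ from those of $u_0$ by $O(h)$, so $|k\cdot\omega|\ge\exp(-L^{4/5})-CLh\ge\frac12\exp(-L^{4/5})$.
\end{itemize}
In the last two cases $k\cdot\tilde\omega=\frac{h^2}6k\cdot\omega$. This proves \eqref{harm}, if $C_1$ is large.

\textbf{Step 4. The averaged flow.} The second component of $F_0$ and the functions $dI_n(F_0^1)$ are invariant under rotations and odd under $\xi\mapsto\check\xi$. This reflection maps every real torus to itself, so these functions vanish for real $\xi$. Near the torus through $\xi^0$, the flow of $\bar Y=Y_0+F_0^1$ is therefore $\xi\mapsto e^{it\varpi(\xi)}\xi$, with $\varpi$ real and constant on tori.

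Differentiating $F_0^1(e^{i\theta}\xi)=e^{i\theta}F_0^1(\xi)$ in $\theta_n$ gives $|\varpi_n-\tilde\omega_n|\le\|dF_0^1\|\le h^2$. In particular $|\varpi_n|\le7n$. The linearized flow is $e^{it\varpi}(1+t(d\bar Y-i\varpi))$, whose norm in $G^{\sigma_1}$ is at most $C(1+|t|)$.

Put $\mathcal U=\Phi^{-1}\circ\Psi^1$, and define
\[
\xi(t)=e^{it\varpi}\xi^0,\qquad u^a(t)=\mathcal U(\xi(t)),\qquad \beta(t,\alpha)=\mathsf b(\xi(t),\alpha).
\]
Then (i) follows from \eqref{nf} and \eqref{strip}. Moreover,
\begin{equation}\label{res}
\mathcal X\circ\mathcal U-d\mathcal U\,\bar Y=\mathcal E\circ\Psi^1+d\mathcal U\,(\mathcal AF-F_0+R)^1 .
\end{equation}
By \eqref{trunc}, \eqref{nf}, \eqref{harm} and Cauchy's estimates, the right side and its differential are $O(h^{N+1/2})$ along $\xi(t)$. The differential is measured from $G^{\sigma_1}$ to $G^{\sigma_1/4}$. This gives the bound for $\partial_tu^a-\mathcal X(u^a)$.

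The second component of \eqref{nf} gives the bound for $X_t$, since $V(u^a)-V(\Pi_Mu^a)$ is exponentially small in $M$. So is $u^a(0)-u(0)$. This proves (ii).

For (iii), let $\dot\xi(t)$ follow the linearized flow of $\bar Y$, with
\[
\dot\xi(t_0)=d\Psi^1(\xi(t_0))^{-1}\Pi_Md\Phi(u^a(t_0))f .
\]
Take $e(t)=d\mathcal U(\xi(t))\dot\xi(t)$. Then $e(t_0)-f=O(e^{-cm})$ in $G^{\sigma_1/4}$. The equation for $e$ follows by differentiating \eqref{res}. \qed

\section{The lifespan for water waves}

Fix $K\ge1$ and put $T=h^{-K}$. Exponents denoted by $C_K$ depend on $K$ but not on $N$, which will be chosen last.

\subsection{The equation for the error}

Let $(\eta^a,\psi^a)$ correspond to $u^a$, and let $V,B$ now denote its surface velocity. By \eqref{shape}, the linearization of \eqref{ww} at $(\eta^a,\psi^a)$, in the unknowns $\dot\eta$ and $\dot\phi=\dot\psi-B\dot\eta$, is
\[
\dot\eta_t+(V\dot\eta)_x=G(\eta^a)\dot\phi,\qquad \dot\phi_t+V\dot\phi_x+\mathfrak a\dot\eta=0,\qquad \mathfrak a=h^{-1}+B_t+VB_x .
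\]
This computation does not require $(\eta^a,\psi^a)$ to be an exact solution. Define
\[
\Theta(t)(\dot\eta,\dot\psi)=(p,q)=\big(h^{-1}X_\alpha\,\dot\eta\circ X,\ \dot\phi\circ X\big).
\]
Since $\beta$ is odd, $p$ and $q$ are even. We discard the constant mode of $q$, while $p$ has mean zero. The linearized system becomes $w_t=(\mathcal L+\mathcal L')w$, where
\begin{gather*}
\mathcal L(p,q)=\big(\ell(1+A_1)\ell q,\ -(1+A_2)p\big),\qquad \mathcal L'(p,q)=((\mathsf rp)_\alpha,\ \mathsf rq_\alpha),\\
\ell=(G_0/h)^{1/2},\qquad 1+A_2=h(\mathfrak a\circ X)/X_\alpha,\qquad \mathsf r=(X_t-V\circ X)/X_\alpha .
\end{gather*}
Here $A_1$ is the operator of Lemma \ref{DN}(a) for $(\beta,\eta^a\circ X)$. For real $t$, both $A_j$ are real and symmetric.

By Proposition \ref{approx}(i), the $A_j$ are holomorphic in $|\im t|\le c$ and have norm at most $h$. This remains true when the coefficients are translated by $a$ with $|\im a|\le c$. Such a translation conjugates $A_j$ by $\tau_a$, so the Fourier matrices satisfy
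\begin{equation}\label{band}
|(A_j)_{nn'}|\le he^{-c|n-n'|}.
\end{equation}

We seek the solution as $(\eta^a,\psi^a)+\Theta^{-1}w$. Then
\begin{equation}\label{err}
w_t=\mathcal Lw+\mathcal N(w),\qquad \mathcal N(w)=\mathcal L'w+\mathcal Q(w)+\mathsf e .
\end{equation}
Here $\mathsf e$ comes from the residual of $u^a$, and $\mathcal Q$ vanishes to second order at $0$. Write $\|w\|_{b,s}=\|e^{2\pi b|D|}w\|_{H^s}$.

\begin{lemma}\label{nonlin}
If $0\le b\le h$ and $\|w\|_{b,5/2}\le h^C$, then
\begin{align*}
\|\mathcal N(w)\|_{b,3/2}&\le h^{-C}\big(\|w\|_{b,5/2}^2+h^N\big),\\
\|\mathcal N(w)\|_{b,2}&\le h^{-C}\big((\|w\|_{b,5/2}+h^N)\|w\|_{b,3}+h^N\big).
\end{align*}
\end{lemma}

\begin{proof}
Proposition \ref{approx}(ii) handles $\mathcal L'w$ and $\mathsf e$. Let $\mathcal Q_a$ be the map $\mathcal Q$ with all its coefficients translated by $a$, so that $\tau_a\mathcal Q(w)=\mathcal Q_a(\tau_aw)$.

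By Lemma \ref{DN}(c) and the algebra property of $H^{3/2}$, the map $(a,w)\mapsto\mathcal Q_a(w)\in H^{3/2}$ is holomorphic and bounded by $h^{-C}$ for $|\im a|\le c$ and $\|w\|_{H^{5/2}}\le h^C$. Cauchy's estimates give $\|\mathcal Q(w)\|_{H^{3/2}}\le h^{-C}\|w\|_{H^{5/2}}^2$. For $0<a<1$ they also give
\[
\|(\tau_a-1)\mathcal Q(w)\|_{H^{3/2}}\le h^{-C}\|w\|_{H^{5/2}}\big(\|(\tau_a-1)w\|_{H^{5/2}}+a\|w\|_{H^{5/2}}\big).
\]
Squaring and integrating against $a^{-2}da$ gains half a derivative on each side. This proves the case $b=0$. For general $b$, apply the same bounds to $\mathcal Q_{\pm ib}(\tau_{\pm ib}w)$.
\end{proof}

We work with the Galerkin approximation
\begin{equation}\label{gal}
w_t=\Pi_{M'}(\mathcal Lw+\mathcal N(w)),\qquad w(t)\in E_{M'}^2,
\end{equation}
whose datum is the projection of the datum of \eqref{err}. All estimates below are uniform for large $M'$. Unmarked norms are $L^2$ norms, and $J(p,q)=(q,-p)$.

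\subsection{Almost conservation law}

The norm
\[
\nn A=\sum_d(1+|d|)\sup_n|A_{n+d,n}|
\]
is submultiplicative. It dominates the operator norms of $A$ and of $|D|^{\pm1/2}A|D|^{\mp1/2}$.

\begin{lemma}\label{adiab}
Let $\Omega$ be an even multiplier with $m\le\Omega_n\le h^{-C_K}$. Let $\mathbf A(t)$ act on $E_{M'}^2$. Assume it is real and symmetric for real $t$, and holomorphic with $\nn{\mathbf A}\le Ch$ for $|\im t|\le c$. Put $\mathcal M=J\Omega^{1/2}(1+\mathbf A)\Omega^{1/2}$. Then for small $h$ there is a real symmetric $Q(t)$, $t\in\mathbb R$, with
\[
\nn{Q-1}\le Ch,\qquad \|Q_t+Q\mathcal M+\mathcal M^TQ\|\le h^K .
\]
\end{lemma}

\begin{proof}
Consider $y_t=J\Omega^{1/2}(1+Z+R)\Omega^{1/2}y$, where $Z,R$ are symmetric and $Z$ commutes with $J$. Initially $Z=0$ and $R=\mathbf A$. Split $R=R^++R^-$, where $R^\pm=\frac12(R\mp JRJ)$. Then $R^+$ commutes with $J$ and $R^-$ anticommutes with it. Define the correction
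\[
S_{nn'}=\frac{\sqrt{\Omega_n\Omega_{n'}}}{\Omega_n+\Omega_{n'}}\,R^-_{nn'},\qquad S'=\Omega^{1/2}S\Omega^{-1/2}.
\]
Both multipliers are bounded by one, so $\nn S,\nn{S'}\le\nn R$. Also $S'+S'^T=R^-$.

Since $S$ is symmetric and anticommutes with $J$, the map $e^S$ is symplectic. Thus $e^Sy$ solves an equation of the same form, with $1+Z+R$ replaced by the symmetric operator
\[
e^{-S'^T}(1+Z+R)e^{-S'}+\Omega^{-1/2}J^{-1}(\partial_te^S)e^{-S}\Omega^{-1/2}=1+(Z+R^+)+R_1 .
\]
On a smaller strip in $t$, Cauchy's estimate gives
\[
\nn{R_1}\le C(h+m^{-1})\sup\nn R .
\]

Iterate $r$ times, and let $\mathsf T$ be the product of the maps $e^S$. The operator $J\Omega^{1/2}(1+Z)\Omega^{1/2}$ is antisymmetric. Hence
\[
\Big|\frac d{dt}\|\mathsf Ty\|^2\Big|\le C_rh^{-C_K}m^{-r}\|y\|^2
\]
for every solution of $y_t=\mathcal My$. Choose $r$ large and put $Q=\mathsf T^T\mathsf T$.
\end{proof}

To apply the lemma, we modify $\ell$ at both ends of the spectrum. Put
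\[
\Lambda=\lceil h^{-8}T^{12}\rceil,\qquad \bar\ell_n=\min(\ell_n,\ell_\Lambda),\qquad \Omega^2=\bar\ell^{\,2}+m^2\Pi_m .
\]
Then $m\le\Omega_n\le Ch^{-1/2}\min(|n|,\Lambda)^{1/2}$. For $0\le t\le T$, define
\begin{gather*}
\sigma(t)=T^{-2}\Big(1-\frac t{2T}\Big),\qquad W=(1+T^{-2}|D|)^{5/2}e^{2\pi\sigma(t)|D|},\\
z=W(\Omega^{-1/2}p,\ \Omega^{1/2}q).
\end{gather*}
Up to factors $h^{\pm C_K}$, the norms $\|z\|$ and $\||D|^{1/2}z\|$ are equivalent to $\|w\|_{\sigma(t),5/2}$ and $\|w\|_{\sigma(t),3}$.

Take $\mathbf A=\operatorname{diag}\big(A_2,\ \bar\ell\,\Omega^{-1}A_1\Omega^{-1}\bar\ell\,\big)$, compressed to $E_{M'}^2$, in Lemma \ref{adiab}. The modified Gevrey energy is
\[
E(t)=\langle Q(t)z,z\rangle\sim\|z\|^2 .
\]

\begin{proposition}\label{almost}
Let $N$ be large depending on $K$. As long as $\|z\|\le h^{2N/3}$,
\[
\frac{dE}{dt}\le\frac CTE+h^{-C_K}\big(\|\Pi_mw\|^2+h^{2N}\big).
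\]
\end{proposition}

\begin{proof}
With $\nu=-2\pi\sigma'(t)=\pi T^{-3}$, equation \eqref{gal} becomes
\[
z_t=\mathcal Mz-\nu|D|z+F_1+F_2+F_3+F_4 .
\]

The first error is the commutator $F_1=(W\mathcal MW^{-1}-\mathcal M)z$. The function $\log W_n$ is Lipschitz with constant $CT^{-2}$. By \eqref{band}, the commutator has entries bounded by $CT^{-2}|nn'|^{1/4}e^{-c|n-n'|}$. Hence
\[
\||D|^{-1/2}F_1\|\le CT^{-2}\|z\| .
\]

The second comes from $\ell(1+A_1)\ell-\bar\ell(1+A_1)\bar\ell$. Its entries vanish unless $\max(|n|,|n'|)>\Lambda$, and then $\Omega\ge c\Lambda^{1/2}$ at the larger index. In the variable $z$ they are therefore bounded by $Ch^{-1}\Lambda^{-1/4}|nn'|^{1/2}e^{-c|n-n'|}$. Hence
\[
\||D|^{-1/2}F_2\|\le Ch\nu\||D|^{1/2}z\| .
\]

The third comes from $-m^2\Pi_mq$, so $\|F_3\|\le h^{-C_K}\|\Pi_mw\|$.

The fourth comes from $\mathcal N(w)$. By Lemma \ref{nonlin}, for $N$ large,
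\[
\||D|^{-1/2}F_4\|\le h\nu\||D|^{1/2}z\|+h^{N-C_K}.
\]

Since $\nn{Q-1}\le Ch$, we have $\langle Q|D|z,z\rangle\ge\frac12\||D|^{1/2}z\|^2$. Lemma \ref{adiab} now gives
\[
\frac{dE}{dt}\le h^K\|z\|^2-\nu\||D|^{1/2}z\|^2+4\||D|^{1/2}z\|\sum_{i=1}^4\||D|^{-1/2}F_i\| .
\]
Apply Young's inequality, and note that $T^{-4}/\nu\le T^{-1}$.
\end{proof}

The low frequencies are controlled by duality.

\begin{lemma}\label{low}
Let $N$ be large depending on $K$. If $t_0\le T$ and $\|z\|\le h^{2N/3}$ on $[0,t_0]$, then $\|\Pi_mw(t_0)\|\le h^{N-C_K}$.
\end{lemma}

\begin{proof}
Let $f$ be $(\cos2\pi n\alpha,0)$ or $(0,\cos2\pi n\alpha)$, with $1\le n\le m$. Write $\Theta(t_0)^{-1}f$ in the variable $u$ of \eqref{u}. Since $n\sigma_1\le1$ and $X$ is close to the identity in a fixed strip, its $G^{\sigma_1}$ norm is at most $h^{-C}$.

Apply Proposition \ref{approx}(iii) to this function, and transform the result by $\Theta$. Since $\mathsf r=O(h^N)$, we obtain $v(t)$ on $[0,T]$ with
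\[
\|v\|_{H^2}\le h^{-C_K},\qquad \|v(t_0)-f\|+\|v_t-\mathcal Lv\|\le h^{N-C_K}.
\]
The symmetry of $A_1,A_2$ gives $\langle J\mathcal Lv,w\rangle+\langle Jv,\mathcal Lw\rangle=0$. Therefore
\[
\frac d{dt}\langle Jv,w\rangle=\langle J(v_t-\mathcal Lv),w\rangle+\langle Jv,\Pi_{M'}\mathcal N(w)\rangle-\langle J(1-\Pi_{M'})v,\mathcal Lw\rangle .
\]
By Lemma \ref{nonlin}, the right side is at most $h^{-C_K}(h^N+h^{4N/3}+1/M')$. Also $\|w(0)\|\le h^{N-C}$. Integrating gives $|\langle Jf,w(t_0)\rangle|\le h^{N-C_K}$ for large $M'$. As $w$ is even, these pairings control $\Pi_mw(t_0)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm}}

By Proposition \ref{generic}, we may assume that $u_0$ is nonresonant. Given $K$, choose $N$ large compared with all the exponents $C_K$ above, and then take $h$ small. Let $u^a$ be given by Proposition \ref{approx}, so that $\|z(0)\|\le h^{N-C_K}$.

On any interval $[0,t_0]\subset[0,T]$ on which $\|z\|\le h^{2N/3}$, Proposition \ref{almost} and Lemma \ref{low} give
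\[
\frac{dE}{dt}\le\frac CTE+h^{2N-C_K}.
\]
Gronwall's inequality then yields $\|z\|\le h^{N-C_K}\le\frac12h^{2N/3}$. By continuity, the solution of \eqref{gal} exists on $[0,T]$ and satisfies
\begin{equation}\label{final}
\sup_{0\le t\le T}\|w(t)\|_{T^{-2}/2,\,5/2}\le h^{N-C_K},
\end{equation}
uniformly for large $M'$.

The equation bounds $w_t$ as well. So a subsequence converges as $M'\to\infty$, uniformly in $t$ and in every Sobolev space, to a solution of \eqref{err} that satisfies \eqref{final}. Then $(\eta^a,\psi^a)+\Theta^{-1}w$ is a smooth solution of \eqref{ww} on $[0,T]$ with the prescribed data.

By \eqref{final}, every Sobolev norm of $w$ of order at most $K+3$ is bounded by $h^{N-C_K}$. For $N$ large this gives $\|u-u^a\|_{H^K}\le h^K$. The distance from $u^a$ to $\T(u_0)$ was bounded in Proposition \ref{approx}(i). The argument for negative times is the same. \qed

\end{document}
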